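\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{open}[thm]{Open Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Weak-type $(1,1)$ bounds for maximal Riesz transforms]{Dimension-free weak-type $(1,1)$ bounds for maximal Riesz transforms and other singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R^{\#}$ be the maximal truncation of the vector Riesz transform on $\R^n$. We prove that
\[
|\{R^{\#}\nu>\lambda\}|\leq \frac{16}{\lambda}\|\nu\|_{M_b(\R^n)}
\]
for all $n$, all $\lambda>0$, and all finite real measures $\nu$. We also prove a dimension-free weak-type $(1,1)$ bound for maximal homogeneous singular integrals whose kernels have any positive amount of Sobolev regularity on the sphere. This covers the individual Riesz transforms of every order. In contrast, the weak-type norm of the full vector of Riesz transforms of order $k\geq3$ is comparable to $n^{k/2-1}$, and the factor $\log n$ in Janakiraman's theorem is sharp for his class of kernels.
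\end{abstract}

\maketitle

\section{Introduction}

For a finite real Borel measure $\nu$ on $\R^n$, the truncated vector Riesz transform and its maximal function are
\[
R^\eps\nu(x):=c_n\int_{|x-y|>\eps}\frac{x-y}{|x-y|^{n+1}}\,d\nu(y),\qquad R^{\#}\nu(x):=\sup_{\eps>0}|R^\eps\nu(x)|,
\]
where $c_n=\Gamma(\frac{n+1}{2})\pi^{-\frac{n+1}{2}}$ and $|\cdot|$ is the Euclidean norm. Letting $\eps\to0$ gives $R=(R_1,\dots,R_n)$. We write $\|g\|_{1,\infty}:=\sup_{\lambda>0}\lambda|\{|g|>\lambda\}|$.

E. M. Stein proved that $R$ is bounded on $L^p$, $1<p<\infty$, with a constant independent of $n$ \cite{Stein83}, and he asked whether the same is true of the weak-type $(1,1)$ inequality \cite{Stein86}. P. Janakiraman \cite{J} obtained the bound $C\log n$ for each $R_j$ and for a general class of homogeneous kernels. D. Spector and C. B. Stockdale \cite{SS} showed for this class that the problem reduces, with no dimensional loss, to finite combinations of Dirac masses. They recovered the bound $C\log n$ in this way.

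Stein's question was recently answered by Y. Ouyang, Spector, and Stockdale \cite{OSS}, who proved $\|Rf\|_{1,\infty}\le2\|f\|_1$ by means of an obstacle problem. R. Ba\~nuelos, M. Hormozi, and A. Volberg then identified the best constant for a single $R_j$ with that of the Hilbert transform \cite{BHV1}. In \cite{BHV2} they obtained dimension-free, and in many cases sharp, bounds for second order Riesz transforms and L\'evy multipliers.

These results concern untruncated operators. Dimension-free bounds for maximal truncations are known when $p>1$ \cite{KW,LMZ,KWZ,KK}. The endpoint was left open, as C. E. Guti\'errez and J. Manfredi point out in \cite[Section 5.7]{GM}: truncation destroys the identity $R(-\Delta)^{1/2}u=-\nabla u$ on which \cite{OSS} rests. The classical route through Cotlar's inequality involves the Hardy--Littlewood maximal function. Its weak-type constant is known to be $O(\log\log n)$ \cite{WYZZZ}, but is not known to be bounded.

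Our main result settles the endpoint problem.

\begin{thm}\label{main}
For every $n\ge1$ and every finite real Borel measure $\nu$ on $\R^n$,
\[
\|R^{\#}\nu\|_{1,\infty}\le16\,\|\nu\|_{M_b(\R^n)}.
\]
\end{thm}

\noindent
Thus the dimension-free estimate for functions and for Dirac masses holds for all components and all truncations simultaneously. We do not claim that $16$ is optimal.

We next turn to general kernels. Let $\sigma$ be the normalized measure on $S^{n-1}$, let $\omega_n$ be the area of $S^{n-1}$, and let $T_\Omega$ be the singular integral with kernel $\Omega(y/|y|)/(\omega_n|y|^n)$. Denote its maximal truncation by $T^{\#}_\Omega$. With $\Delta_S$ the spherical Laplacian, put
\[
\|\Omega\|_{(s)}:=\|(I-n^{-1}\Delta_S)^{s/2}\Omega\|_{L^2(\sigma)}.
\]

\begin{thm}\label{general}
There is an absolute constant $C$ such that, if $n\ge2$, $0<s\le1$, and $\Omega$ has mean zero, then
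\[
\|T_\Omega^{\#}\nu\|_{1,\infty}\le\frac Cs\|\Omega\|_{(s)}\|\nu\|_{M_b(\R^n)}
\]
for all finite real measures $\nu$. In particular, if $\Omega$ is a polynomial of degree at most $k$ with mean zero, the inequality holds with the constant $C\log(2+k)\|\Omega\|_{L^2(\sigma)}$.
\end{thm}

\noindent
This applies to Riesz transforms of every order; see Example \ref{higher}. For orders three and higher we know of no earlier dimension-free endpoint bound, even without truncations.

The last two theorems show where independence of the dimension ends. Let $R^{(k)}f:=(R_{j_1}\cdots R_{j_k}f)_{1\le j_1,\dots,j_k\le n}$. This is an isometry on $L^2$, and its weak-type norm is at most $2$ for $k=1,2$ \cite{OSS,BHV2}.

\begin{thm}\label{vector}
For each $k\ge3$ there is a constant $C_k$ such that, for all $n\ge2$,
\[
C_k^{-1}n^{k/2-1}\le\|R^{(k)}\|_{L^1\to L^{1,\infty}}\le C_k\,n^{k/2-1}.
\]
The lower bound is produced by a single Dirac mass.
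\end{thm}

The class of \cite{J,SS} consists of the $\Omega$ with mean zero, extended homogeneously of degree zero, for which
\begin{equation}\label{jan}
\int_{S^{n-1}}|\Omega(\theta-\delta v)-\Omega(\theta)|\,d\sigma(\theta)\le Cn\delta\|\Omega\|_{L^1(\sigma)},\qquad v\in S^{n-1},\quad 0<\delta<\tfrac1n.
\end{equation}
The Riesz kernels satisfy this with $\sqrt n$ in place of $n$ on the right. Even under this stronger condition, the logarithm cannot be removed.

\begin{thm}\label{sharp}
There are absolute constants $c,C>0$ such that, for all large $n$, there is a smooth odd $\Omega$ with $1\le\|\Omega\|_{L^1(\sigma)}\le5$ which satisfies \eqref{jan} with $C\sqrt n\,\delta$ in place of $Cn\delta$, and for which
\[
\|T_\Omega\|_{L^1\to L^{1,\infty}}\ge c\log n.
\]
\end{thm}

\noindent
Consequently, the Dirac mass term cannot be dropped from the general reduction \cite[Theorem 4.1]{SS}, and its logarithmic estimate \cite[Theorem 4.2]{SS} has the right order. We have not been able to decide the following.

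\begin{open}
Does Theorem \ref{general} hold with the constant $C\|\Omega\|_{L^2(\sigma)}$? Does the maximal truncation of the full matrix $R^{(2)}$ satisfy a dimension-free weak-type $(1,1)$ bound?
\end{open}

\noindent
In a fixed dimension, $T_\Omega$ is of weak type $(1,1)$ without any smoothness of $\Omega\in L^2$ \cite{Seeger}.

Our upper bounds start from the decomposition $f=\mu+Lu$ used in \cite{OSS}, which goes back to H. Br\'ezis and W. Strauss \cite{BS}. For Theorem \ref{main} we use it twice. With $L=-\Delta$, it controls a maximal function involving a supremum over all directions, and this function dominates the error between sharp and smooth truncations. With $L=(-\Delta)^{1/2}$, it gives a square function estimate on $\{u=0\}$ which replaces locality. That estimate comes from applying a concave function to a solution, a standard device in Littlewood--Paley theory \cite{SteinTopics}; see \cite{LLL} for a recent endpoint bound for the Poisson $g$-function.

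For Theorem \ref{general} we dominate a nonlocal term on $\{u=0\}$ by $-Lu$, as in \cite[Theorem 3.4]{BHV2}. The new point is that $L$ is constructed from the given kernel, by the iteration of J. L. Rubio de Francia \cite{RdF} carried out in Gaussian space. Gaussian representations of Riesz transforms were used for $p>1$ by G. Pisier \cite{Pisier}.

Section \ref{prelim} fixes notation and states the results that we quote. Section \ref{lemmas} contains the lemmas, and Section \ref{results} the proofs of the four theorems.

\section{Preliminaries}\label{prelim}

Functions are real-valued, $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$, and $C$ denotes an absolute constant. Tensors carry the Euclidean norm.

\begin{defin}
For $\Omega\in L^2(\sigma)$ with mean zero, let $K(y):=\Omega(y/|y|)/(\omega_n|y|^n)$ and
\[
T_\Omega^{\#}\nu(x):=\sup_{\eps>0}\Big|\int_{|x-y|>\eps}K(x-y)\,d\nu(y)\Big|.
\]
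\end{defin}

\noindent
With this normalization, $\|\Omega\|_{L^1(\sigma)}$ agrees with the quantity used in \cite{J,SS}.

It suffices to prove Theorems \ref{main} and \ref{general} for $\nu=f\,dx$ with $f\in L^1\cap L^\infty$. Indeed, the truncated kernels belong to $L^2$. If $f_m$ are Gaussian mollifications of $\nu$, the truncated transforms of $f_m$ therefore converge in $L^2$ to those of $\nu$. Along a subsequence they converge almost everywhere for all rational $\eps$. Since the truncations are right-continuous in $\eps$ for almost every $x$, Fatou's lemma applies.

\begin{example}
The transform $R_j$ corresponds to $\Omega(\theta)=\omega_nc_n\theta_j$. Here $\omega_nc_n\le C\sqrt n$, and
\begin{equation}\label{2pi}
\omega_nc_n\int_{S^{n-1}}|v\cdot\theta|\,d\sigma(\theta)=\frac2\pi,\qquad v\in S^{n-1}.
\end{equation}
\end{example}

\begin{example}\label{higher}
Let $P$ be a homogeneous harmonic polynomial of degree $k\geq1$. By \cite[Chapter III, \S3]{SteinSI}, the multiplier $(-i)^kP(\xi)/|\xi|^k$ corresponds to
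\begin{equation}\label{hecke}
\Omega=\frac{2\Gamma(\frac{n+k}2)}{\Gamma(\frac n2)\Gamma(\frac k2)}\,P|_{S^{n-1}}.
\end{equation}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. Since $\int|z|^kd\gamma=2^{k/2}\Gamma(\frac{n+k}2)/\Gamma(\frac n2)$, the Cauchy--Schwarz inequality gives $\|\Omega\|_{L^2(\sigma)}\le2^{1-k/2}\Gamma(\frac k2)^{-1}\|P\|_{L^2(\gamma)}$. The last norm equals $1$ for a product of distinct coordinates and is at most $\sqrt2$ for $x_j^2-|x|^2/n$.
\end{example}

Let $\Lambda:=(-\Delta)^{1/2}$. The Poisson and conjugate Poisson kernels are
\[
P_t(y):=\frac{c_nt}{(t^2+|y|^2)^{\frac{n+1}2}},\qquad Q_t(y):=\frac{c_ny}{(t^2+|y|^2)^{\frac{n+1}2}},
\]
and we have $Q_t*f=P_t*Rf$ and $R\Lambda u=-\nabla u$.

We also write $\gamma$ for the Gaussian density. Let $\Pi_d$ be the projection in $L^2(\gamma)$ onto Hermite polynomials of degree $d$, so that $\sum_dd\,\Pi_d$ generates the Ornstein--Uhlenbeck semigroup. For $w\in L^2(\gamma)$ put
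\[
\|w\|_{\gamma,s}^2:=\sum_{d\geq0}(1+d)^s\|\Pi_dw\|_{L^2(\gamma)}^2,\qquad \bar w:=\int w\,d\gamma,\qquad [w]_r(y):=r^{-n}(w\gamma)(y/r).
\]
We abbreviate $\|w\|_\gamma:=\|w\|_{\gamma,0}$. Mehler's formula says that $\E[w(a')\,|\,a]=\sum_dq^d\Pi_dw(a)$ when $a,a'$ are jointly Gaussian standard vectors with cross-covariance $qI$.

We quote two inequalities. For the heat, Poisson, and Ornstein--Uhlenbeck semigroups $e^{-tA}$, Rota's theorem and Doob's inequality give \cite[Chapter IV]{SteinTopics}
\begin{equation}\label{semigroup}
\big\|\sup_{t>0}|e^{-tA}g|\big\|_2\le2\|g\|_2.
\end{equation}
Next, if $W\in W^{2,2}(\R^n)$ takes values in a finite-dimensional Hilbert space and $\Delta W\in L^1$, then \cite[Theorem 3.7]{BHV2}
\begin{equation}\label{hessian}
\|\nabla^2W\|_{1,\infty}\le2\|\Delta W\|_1.
\end{equation}
The second inequality is used only for Theorem \ref{vector}.

\section{Lemmas}\label{lemmas}

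The first lemma is a variant of \cite[Theorem 1.2]{OSS} and \cite[Theorem 2.1]{BHV2}. We include a proof by the resolvent method of \cite{BS}.

\begin{lemma}\label{decomp}
Let $0<\alpha\le2$, and let $L$ be a Fourier multiplier with real symbol $\psi$ comparable to $|\xi|^\alpha$, such that each $e^{-tL}$ is convolution with a probability measure. If $0\le f\in L^1\cap L^\infty$ and $\lambda>0$, then
\[
f=\mu+Lu,
\]
where $0\le u\in L^1\cap H^\alpha$, $0\le\mu\le\lambda$, $\|\mu\|_1\le\|f\|_1$, and $\mu=\lambda$ a.e. on $E:=\{u>0\}$. In particular, $|E|\le\|f\|_1/\lambda$ and $\|\mu\|_2^2\le\lambda\|f\|_1$.

If moreover $\psi(\xi)=\int(1-\cos(y\cdot\xi))J(y)\,dy$ with $J\ge0$ even, then $J*u\le\mu$ a.e. outside $E$.
\end{lemma}

\begin{proof}
For $a>0$, the operator $(a+L)^{-1}$ is convolution with a positive measure of mass $1/a$. So for $0<\eps<1$ the map
\[
u\mapsto(\eps+\lambda/\eps+L)^{-1}\big(f+(\lambda/\eps)(u-\eps)_+\big)
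\]
is a strict contraction on the nonnegative functions in $L^1\cap L^2$. Its fixed point satisfies
\[
(\eps+L)u_\eps+\mu_\eps=f,\qquad \mu_\eps:=(\lambda/\eps)\min(u_\eps,\eps).
\]
Integrating the fixed point equation gives $\|\mu_\eps\|_1\le\|f\|_1$. Hence $\mu_\eps$ and $Lu_\eps$ are bounded in $L^2$.

The function $w_\eps:=(u_\eps-\eps)_+$ vanishes outside a set of measure at most $m:=\|f\|_1/\lambda$, and $u_\eps-w_\eps=\eps\mu_\eps/\lambda$ is bounded in $L^2$. Since $\|\widehat w_\eps\|_\infty\le m^{1/2}\|w_\eps\|_2$, there is $\delta>0$, independent of $\eps$, such that the part of $w_\eps$ with frequencies $|\xi|<\delta$ has norm at most $\frac12\|w_\eps\|_2$. The part with frequencies $|\xi|\ge\delta$ is bounded in $L^2$ because $Lu_\eps$ and $u_\eps-w_\eps$ are. Thus $u_\eps$ is bounded in $H^\alpha$.

Along a sequence $\eps\to0$, we have $u_\eps\to u$ weakly in $H^\alpha$ and almost everywhere, and $\mu_\eps\to\mu$ weakly in $L^2$. The equation and the bounds on $\mu_\eps$ pass to the limit. At almost every point of $E$ we eventually have $\mu_\eps=\lambda$, so $\mu=\lambda$ there. Since $|E|<\infty$, we have $u\in L^1$.

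For the last assertion, let $L_\delta$ be the operator associated with $J_\delta:=J\chi_{\{|y|>\delta\}}$. Its symbol increases to $\psi$ as $\delta\to0$, so $L_\delta u\to Lu$ in $L^2$. Outside $E$ we have $-L_\delta u=J_\delta*u$. Therefore $J*u=-Lu=\mu-f\le\mu$ a.e. there.
\end{proof}

Our substitute for the Hardy--Littlewood maximal function is
\[
\mathcal Nf(x):=\sup_{v\in S^{n-1}}\ \sup_{r>0}\ \frac{c_n}r\int_{|y|<r}\frac{|v\cdot y|}{|y|^n}|f(x-y)|\,dy.
\]
By the layer-cake formula, every nonincreasing $H:(0,\infty)\to[0,\infty)$ satisfies
\begin{equation}\label{layer}
c_n\int\frac{|v\cdot y|}{|y|^n}H(|y|)\,|f(x-y)|\,dy\le\mathcal Nf(x)\int_0^\infty H(r)\,dr.
\end{equation}

\begin{lemma}\label{directional}
For $f\in L^1\cap L^\infty$, we have $\|\mathcal Nf\|_{1,\infty}\le\frac4\pi\|f\|_1$.
\end{lemma}

\begin{proof}
We may assume $f\ge0$. Apply Lemma \ref{decomp} with $L=-\Delta$. Since $\Delta u$ is bounded, $u$ is $C^1$. It suffices to show that $\mathcal Nf(x)\le4\lambda/\pi$ whenever $u(x)=0$. We take $x=0$. As $u\ge0$, we have $u(y)=o(|y|)$.

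Fix $v\in S^{n-1}$ and $0<\delta<r$, and set
\[
g(y):=|v\cdot y|,\qquad h(\rho):=\big(\max(\rho,\delta)^{-n}-r^{-n}\big)_+,\qquad\varphi(y):=g(y)h(|y|).
\]
We have $\Delta g\ge0$, $y\cdot\nabla g=g$, and $\rho^{n+1}h'(\rho)=-n\chi_{(\delta,r)}(\rho)$. Hence, as measures,
\[
\Delta\varphi=h\,\Delta g+g\,\rho^{-n-1}(\rho^{n+1}h')'\ge-n\delta^{-n-1}g\,\mathcal H^{n-1}|_{\{|y|=\delta\}},
\]
where $\rho=|y|$. Since $f-\lambda\le-\Delta u$ and $u\ge0$, it follows that
\[
\int\varphi\,(f-\lambda)\,dy\le-\int u\,d(\Delta\varphi)\le\frac{n\omega_n}{\delta}\max_{|y|=\delta}u(y).
\]
The right side tends to zero with $\delta$. Using \eqref{2pi}, we obtain
\[
c_n\int_{|y|<r}|v\cdot y|\big(|y|^{-n}-r^{-n}\big)f(y)\,dy\le\frac{2\lambda}\pi\int_0^r\Big(1-\frac{\rho^n}{r^n}\Big)d\rho=\frac{2\lambda}{\pi}\frac{n}{n+1}\,r.
\]
Given $r_0>0$, take $r=(n+1)^{1/n}r_0\le2r_0$. For $|y|<r_0$ we have $|y|^{-n}-r^{-n}\ge\frac n{n+1}|y|^{-n}$, and the claim follows.
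\end{proof}

Next apply Lemma \ref{decomp} with $L=\Lambda$, for which $J(y)=c_n|y|^{-n-1}$, and define
\begin{equation}\label{V}
V(x,t):=\frac{P_t*u(x)}t=c_n\int\frac{u(x-y)}{(t^2+|y|^2)^{\frac{n+1}2}}\,dy.
\end{equation}
Unless $u=0$, this is strictly decreasing in $t$, and $V(x,0)=J*u(x)\le\mu(x)\le\lambda$ a.e. outside $E$.

\begin{lemma}\label{square}
For $\kappa\ge\lambda$,
\[
\int_{\R^n}\min(V(x,0),\kappa)\,dx\le\frac\kappa\lambda\|f\|_1
\qquad\text{and}\qquad
\iint_{\{V<\kappa\}}t|\nabla_{x,t}V|^2\,dx\,dt\le\frac{\kappa^2}\lambda\|f\|_1.
\]
\end{lemma}

\begin{proof}
The first integral is at most $\kappa|E|+\int_{\R^n\setminus E}\mu\le\frac\kappa\lambda\|\mu\|_1$.

For the second, let $\Phi(r)=r-r^2/(2\kappa)$ on $[0,\kappa]$ and $\Phi(r)=\kappa/2$ for $r>\kappa$. Since $tV$ is harmonic,
\begin{equation}\label{Veq}
\big(\Delta_x+\partial_t^2+\tfrac2t\partial_t\big)V=0.
\end{equation}
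The same operator applied to $\Phi(V)$ therefore gives $-\kappa^{-1}\chi_{\{V<\kappa\}}|\nabla_{x,t}V|^2$. Locally uniformly in $t>0$, the function $V$ and its derivatives are bounded and integrable in $x$. So we may integrate in $x$, and $g(t):=t\int\Phi(V(x,t))\,dx$ satisfies
\[
-g''(t)=\frac t\kappa\int_{\{V(\cdot,t)<\kappa\}}|\nabla_{x,t}V|^2\,dx.
\]
Thus $g$ is concave and nonnegative on $(0,\infty)$, which implies $0\le g'(t)\le g(t)/t$. For every $t_0>0$ we conclude that
\[
-\int_{t_0}^\infty g''\,dt\le\frac{g(t_0)}{t_0}\le\int\min(V(x,0),\kappa)\,dx.\qedhere
\]
\end{proof}

The remaining lemmas are for Theorem \ref{general}. Fix $0<s\le1$ and write $m(x):=\min(x^{1/2},x^{-s/2})$, with $m(0)=0$. The next lemma is a spectral version of an argument from \cite{DR}.

\begin{lemma}\label{spectral}
Let $A$ be $-\Delta$ or the Ornstein--Uhlenbeck generator, acting on the corresponding $L^2$ space. Let $(F_\tau)_{\tau>0}$ be a measurable family in $L^2$ with $\int_c^\infty\|F_\tau\|_2\frac{d\tau}\tau<\infty$ for all $c>0$. Suppose that there is a measure $\varpi$ on $[0,\infty)$ of total mass $a^2$ such that
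\[
\|\chi_I(A)F_\tau\|_2^2\le\int_Im(\tau^2x)^2\,d\varpi(x)
\]
for all Borel sets $I$ and all $\tau$. Then $\big\|\sup_{c>0}|\int_c^\infty F_\tau\frac{d\tau}\tau|\big\|_2\le Ca/s$.
\end{lemma}

\begin{proof}
For integers $j,\ell$, let $I_\ell:=[4^\ell,4^{\ell+1})$ and $F_{j,\ell}:=\int_{2^j}^{2^{j+1}}\chi_{I_\ell}(A)F_\tau\frac{d\tau}\tau$. Then $\|F_{j,\ell}\|_2\le C2^{-s|j+\ell|}\varpi(I_\ell)^{1/2}$. By orthogonality, $F^{i}:=\sum_\ell F_{i-\ell,\ell}$ has norm at most $C2^{-s|i|}a$. Rounding $c$ up to a power of $2$ gives
\[
\sup_c\Big|\int_c^\infty F_\tau\frac{d\tau}\tau\Big|\le\Big(\int_0^\infty|F_\tau|^2\frac{d\tau}\tau\Big)^{1/2}+\sum_{i\in\mathbb Z}\sup_{\ell\in\mathbb Z}\big|\chi_{[0,4^\ell)}(A)F^i\big|.
\]
The first term has norm at most $Ca/\sqrt s$. The operator $g\mapsto\sup_\ell|\chi_{[0,4^\ell)}(A)g|$ is bounded on $L^2$ with an absolute constant, by \eqref{semigroup} and the bound $\sum_\ell|\chi_{[0,4^\ell)}(x)-e^{-4^{-\ell}x}|^2\le C$. Summing in $i$ finishes the proof.
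\end{proof}

For $0<\tau<1$ put $\tau':=\sqrt{1-\tau^2}$. Given $\Theta,w\in L^2(\gamma)$ and independent standard Gaussian vectors $a,b$, define $B_\tau(z):=\E[\Theta(a)w(b)\,|\,\tau a+\tau'b=z]$. Then
\begin{equation}\label{conv}
[\Theta]_{t\tau}*[w]_{t\tau'}=[B_\tau]_t,\qquad t>0.
\end{equation}

\begin{lemma}\label{hermite}
Suppose that $\bar\Theta=0$ and $\|\Theta\|_{\gamma,s}<\infty$. Then:
\begin{enumerate}
\item $|\widehat{[\Theta]_\rho}(\xi)|\le m(\rho^2|\xi|^2)\|\Theta\|_{\gamma,s}$;
\item $\|\Pi_dB_\tau\|_\gamma\le m(\tau^2d)\,a_d$, where $a_d$ is independent of $\tau$ and $\sum_da_d^2=\|\Theta\|_{\gamma,s}^2\|w\|_\gamma^2$;
\item $\|B_\tau-\bar w\Theta\|_\gamma\le2(\tau')^s\|\Theta\|_{\gamma,s}\|w\|_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Poisson or binomial random variable $k$ with mean $x>0$ satisfies $\mathbb P(k\ge1)\le x$ and $\E(1+k)^{-1}\le1/x$. By Jensen's inequality,
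\begin{equation}\label{binomial}
\E\big[\chi_{\{k\ge1\}}(1+k)^{-s}\big]\le m(x)^2.
\end{equation}
The component of degree $k$ of $z\mapsto e^{-i\rho\xi\cdot z}$ has squared norm $e^{-x}x^k/k!$, where $x=\rho^2|\xi|^2$. So (1) follows from the Cauchy--Schwarz inequality and \eqref{binomial}.

Let $h$ be a unit vector in the range of $\Pi_d$. Write $h(\tau a+\tau'b)=\sum_{k=0}^dh_k(a,b)$, where $h_k$ has Hermite degree $k$ in $a$ and $d-k$ in $b$. Replacing $a$ by a $q$-correlated copy and using Mehler's formula gives $\sum_kq^k\|h_k\|^2=(q\tau^2+\tau'^2)^d$. Thus the numbers $\|h_k\|^2$ form the binomial law with parameters $d$ and $\tau^2$. Now
\begin{equation}\label{pairing}
\langle B_\tau,h\rangle=\sum_{k=1}^d\langle\Pi_k\Theta\otimes\Pi_{d-k}w,h_k\rangle.
\end{equation}
Cauchy--Schwarz and \eqref{binomial} give (2), with $a_d^2:=\sum_{k\le d}(1+k)^s\|\Pi_k\Theta\|_\gamma^2\|\Pi_{d-k}w\|_\gamma^2$.

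The term $k=d$ in \eqref{pairing} equals $\tau^d\bar w\langle\Theta,h\rangle$. For $k<d$ we have $(1+k)^{-1}\le(d-k)/d$, and so $\E[\chi_{\{k<d\}}(1+k)^{-s}]\le(\tau')^{2s}$. Hence
\[
\|\Pi_d(B_\tau-\bar w\Theta)\|_\gamma\le(\tau')^sa_d+(1-\tau^d)\,|\bar w|\,\|\Pi_d\Theta\|_\gamma.
\]
Since $1-\tau^d\le\min(1,d\tau'^2)\le d^{s/2}(\tau')^s$, this proves (3).
\end{proof}

\section{Main Results}\label{results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in L^1\cap L^\infty$. We first claim that
\begin{equation}\label{compare}
|R^\eps f-Q_t*f|\le\tfrac32\,\mathcal Nf\qquad\text{for}\quad t=\frac{a\eps}{\sqrt{n+1}},\quad\frac12\le a\le\frac e2.
\end{equation}
With $r=|y|/\eps$, the kernel of the difference is
\[
\frac{c_ny}{|y|^n}\cdot\frac1{\eps r}\bigg(\chi_{\{r>1\}}-\Big(1+\frac{a^2}{(n+1)r^2}\Big)^{-\frac{n+1}2}\bigg).
\]
The power appearing here lies between $1-\frac{a^2}{2r^2}$ and $(1+\frac{a^2}{2r^2})^{-1}$. So the factor after $c_ny/|y|^n$ is at most $\eps^{-1}H(r)$ in absolute value, where
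\[
H(r):=\max\Big(\frac1{\sqrt2\,a},\frac{a^2}2\Big)\quad\text{for }r\le1,\qquad H(r):=\frac{a^2}{2r^3}\quad\text{for }r>1.
\]
The function $H$ is nonincreasing. Its integral, $\max(\frac1{\sqrt2a},\frac{a^2}2)+\frac{a^2}4$, is convex in $a$ and is less than $\frac32$ at $a=\frac12$ and $a=\frac e2$. Pairing with a unit vector $v$ and using \eqref{layer} proves \eqref{compare}.

Now fix $h>0$, and apply Lemma \ref{decomp} with $L=\Lambda$ at level $h$ to $f^+$ and $f^-$. We obtain $\mu_\pm$, $u_\pm$, $E_\pm$, and the functions $V_\pm$ of \eqref{V}. Put $\mu=\mu_+-\mu_-$ and $E=E_+\cup E_-$. Then $|E|\le\|f\|_1/h$, $\|\mu\|_2^2\le h\|f\|_1$, and
\[
Q_t*f=P_t*R\mu-t\nabla_xV_++t\nabla_xV_-.
\]
The interval of values of $t$ in \eqref{compare} has measure one for $dt/t$. Averaging over it and applying the Cauchy--Schwarz inequality gives
\[
R^{\#}f\le\tfrac32\,\mathcal Nf+F,\qquad F:=\sup_{t>0}P_t*|R\mu|+\sum_\pm\Big(\int_0^\infty t|\nabla_xV_\pm|^2\,dt\Big)^{1/2}.
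\]
For almost every $x\notin E$ we have $V_\pm(x,t)<h$ for all $t>0$. By \eqref{semigroup} and Lemma \ref{square} with $\kappa=h$,
\[
\|F\|_{L^2(\R^n\setminus E)}\le2\|\mu\|_2+\sum_\pm(h\|f^\pm\|_1)^{1/2}\le(2+\sqrt2)(h\|f\|_1)^{1/2}.
\]
Lemma \ref{directional} and Chebyshev's inequality now yield
\begin{align*}
|\{R^{\#}f>\lambda\}|&\le|\{\tfrac32\mathcal Nf>\tfrac\lambda3\}|+|E|+|\{x\notin E:F(x)>\tfrac{2\lambda}3\}|\\
&\le\Big(\frac{18}{\pi\lambda}+\frac1h+\frac{9(2+\sqrt2)^2h}{4\lambda^2}\Big)\|f\|_1.
\end{align*}
Choosing $h=\frac{2\lambda}{3(2+\sqrt2)}$ gives the constant $\frac{18}\pi+3(2+\sqrt2)<16$.
\end{proof}

Before proving Theorem \ref{general}, we establish a version for smooth truncations. Let $\eta(r):=\min(1,(r-1)_+)$. For $\Theta\in L^2(\gamma)$ define
\[
\phi_\eps:=\int_0^\infty\eta(\rho/\eps)[\Theta]_\rho\frac{d\rho}\rho,\qquad S_\Theta f:=\sup_{\eps>0}|\phi_\eps*f|.
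\]
The integral converges in $L^2(\R^n)$ and depends continuously on $\eps$, because $\|[\Theta]_\rho\|_2=\rho^{-n/2}\|[\Theta]_1\|_2$.

\begin{thm}\label{smooth}
If $0<s\le1$, $\bar\Theta=0$, and $0\le f\in L^1\cap L^\infty$, then
\[
\|S_\Theta f\|_{1,\infty}\le\frac Cs\|\Theta\|_{\gamma,s}\|f\|_1.
\]
\end{thm}

\begin{proof}
Let $\alpha:=s/2$ and $M:=C_0\|\Theta\|_{\gamma,s}/s$, where $C_0$ is a large absolute constant. We may assume $0<M<\infty$. Since $\eta(\rho/\eps)=\int_1^2\chi_{\{\rho>c\eps\}}dc$, Lemma \ref{hermite}(1) and Lemma \ref{spectral} with $F_\tau=[\Theta]_\tau*g$ give
\begin{equation}\label{L2}
\|S_\Theta g\|_2\le M\|g\|_2,\qquad g\in L^1\cap L^2.
\end{equation}

\emph{Step 1: an operator on $L^2(\gamma)$.} For $w\in L^2(\gamma)$ and $t>0$, set
\[
G_t:=\int_0^1\big(\eta(t\tau)B_\tau-\eta(t)\tau^\alpha\bar w\Theta\big)\frac{d\tau}{\tau(\tau')^{2+\alpha}},\qquad\mathcal Aw:=\sup_{t>0}|G_t|.
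\]
Note that $G_t=0$ for $t\le1$. We claim that
\begin{equation}\label{Abound}
\|\mathcal Aw\|_\gamma\le M\|w\|_\gamma.
\end{equation}
For $\tau\ge\frac12$, the expression in parentheses is at most $|B_\tau-\bar w\Theta|+C\tau'^2|\bar w\Theta|$ in absolute value, uniformly in $t$. By Lemma \ref{hermite}(3), this range contributes at most
\[
C\|\Theta\|_{\gamma,s}\|w\|_\gamma\int_0^1(\tau')^{s-1-\alpha}\,d\tau'\le\frac Cs\|\Theta\|_{\gamma,s}\|w\|_\gamma.
\]
For $\tau<\frac12$, the term containing $\bar w\Theta$ obeys the same bound, since $\int_0^1\tau^{\alpha-1}d\tau=2/s$. So does the term containing $B_\tau$, by Lemma \ref{hermite}(2) and Lemma \ref{spectral} with $F_\tau=\chi_{\{\tau<1/2\}}(\tau')^{-2-\alpha}B_\tau$ and $\varpi=C\sum_da_d^2\delta_d$. This proves \eqref{Abound}.

\emph{Step 2: choice of the generator.} Define
\[
w_0:=1,\qquad w_{j+1}(z):=\frac{\mathcal Aw_j(z)+\mathcal Aw_j(-z)}{4M},\qquad w:=\sum_{j\ge0}w_j.
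\]
The series converges in $L^2(\gamma)$ by \eqref{Abound}. The function $w$ is even and $w\ge1$. Since $\mathcal A$ is sublinear and bounded, $\mathcal Aw\le\sum_j\mathcal Aw_j\le4Mw$. From now on $B_\tau$ and $G_t$ refer to this $w$. Put
\[
J:=\int_0^\infty[w]_r\frac{dr}{r^{1+\alpha}},\qquad\psi(\xi):=\int(1-\cos(y\cdot\xi))J(y)\,dy=\int_0^\infty\big(\bar w-\widehat{[w]_r}(\xi)\big)\frac{dr}{r^{1+\alpha}}.
\]
Then $\psi(\xi)$ is a positive constant times $\int|z\cdot\xi|^\alpha w(z)\,d\gamma(z)$, so it is comparable to $|\xi|^\alpha$. It is the symbol of a symmetric stable generator $L$, to which Lemma \ref{decomp} applies.

\emph{Step 3: domination of $L\phi_\eps$.} We claim that
\begin{equation}\label{kernel}
-\psi\,\widehat{\phi_\eps}=\widehat{\Gamma_\eps},\qquad\text{where}\quad\Gamma_\eps:=\int_\eps^\infty[G_{t/\eps}]_t\frac{dt}{t^{1+\alpha}}\in L^1(\R^n).
\end{equation}
By Lemma \ref{hermite}(1), the left side is the absolutely convergent integral
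\[
\int_0^\infty\!\!\int_0^\infty\eta(\rho/\eps)\,\widehat{[\Theta]_\rho}(\xi)\big(\widehat{[w]_r}(\xi)-\bar w\big)\frac{d\rho}\rho\frac{dr}{r^{1+\alpha}}.
\]
Fix $\tau_0<1$ and restrict the integration to $r/\rho>\tau_0'/\tau_0$. The two terms then converge absolutely and can be treated separately. In the first, substitute $\rho=t\tau$ and $r=t\tau'$, and use \eqref{conv}. In the second, substitute $\rho=t$ and $r=t\tau'/\tau$. The measure $\frac{d\rho}\rho\frac{dr}{r^{1+\alpha}}$ becomes, respectively,
\[
\frac{dt}{t^{1+\alpha}}\frac{d\tau}{\tau(\tau')^{2+\alpha}}\qquad\text{and}\qquad\frac{dt}{t^{1+\alpha}}\frac{\tau^\alpha\,d\tau}{\tau(\tau')^{2+\alpha}}.
\]
We obtain $\widehat{\Gamma_\eps}$ with the integral defining $G_t$ restricted to $\tau<\tau_0$. The estimate for $\tau\ge\frac12$ in Step 1 allows us to let $\tau_0\to1$, and \eqref{kernel} follows. Since $|G_t|\le4Mw$, we have $|\Gamma_\eps|\le4MJ$.

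\emph{Step 4: conclusion.} Write $f=\mu+Lu$ at level $\lambda$. By \eqref{kernel} and the last assertion of Lemma \ref{decomp},
\[
|\phi_\eps*Lu|=|\Gamma_\eps*u|\le4M\,J*u\le4M\lambda\qquad\text{a.e. outside }E.
\]
By continuity, the supremum in $S_\Theta$ may be taken over rational $\eps$. Hence $S_\Theta f\le S_\Theta\mu+4M\lambda$ a.e. outside $E$, and \eqref{L2} gives
\[
|\{S_\Theta f>5M\lambda\}|\le|E|+\lambda^{-2}\|\mu\|_2^2\le\frac2\lambda\|f\|_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We may assume $0\le f\in L^1\cap L^\infty$. Associate to $\Omega$ the function $\Theta(z):=\Omega(z/|z|)|z|^2/n$, which satisfies $\bar\Theta=0$. Polar coordinates give
\[
\|\Theta\|_{\gamma,0}^2=(1+\tfrac2n)\|\Omega\|_{L^2(\sigma)}^2,\qquad\|\Theta\|_{\gamma,1}^2=(1+\tfrac6n)\|\Omega\|_{L^2(\sigma)}^2+\tfrac1n\|\nabla_S\Omega\|_{L^2(\sigma)}^2.
\]
By interpolation, $\|\Theta\|_{\gamma,s}\le2\|\Omega\|_{(s)}$.

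Let $\Theta'$ be associated in the same way to $\Omega':=|\Omega|-\|\Omega\|_{L^1(\sigma)}$. We have $\|\Omega'\|_{(s)}\le\|\,|\Omega|\,\|_{(s)}\le\|\Omega\|_{(s)}$. The last inequality is clear for $s=1$. For $s<1$ it follows from the positivity of $e^{-tA}$, where $A=I-n^{-1}\Delta_S$, because $A^s$ is a positive multiple of $\int_0^\infty(I-e^{-tA})t^{-1-s}dt$.

Let $\zeta>0$ be a random variable such that $n\zeta^2$ is chi-squared with $n+2$ degrees of freedom, and put $\Psi(r):=\E\,\eta(r/\zeta)$. The substitution $\rho=|y|/(\sqrt n\,\zeta)$ in the definition of $\phi_\eps$ shows that
\[
\phi_{\eps/\sqrt n}(y)=K(y)\Psi(|y|/\eps).
\]
Since $\E\zeta^2\le2$ and $\E\zeta^{-2}=1$, we have $\Psi(r)\le r^2$, $1-\Psi(r)\le8r^{-2}$, and $\mathbb P(\frac12\le\zeta\le2)\ge\frac14$. It follows that $\Psi_1(r):=\Psi(4r)-\Psi(r/4)$ satisfies
\[
\tfrac14\chi_{[1,2]}(r)\le\Psi_1(r)\le C\min(r^2,r^{-2}),\qquad|\chi_{\{r>1\}}-\Psi(r)|\le C\sum_{j\in\mathbb Z}4^{-|j|}\Psi_1(2^jr).
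\]
Therefore
\[
T_\Omega^{\#}f(x)\le S_\Theta f(x)+C\sup_{\eps>0}\int\frac{|\Omega(y/|y|)|}{\omega_n|y|^n}\Psi_1(|y|/\eps)f(x-y)\,dy.
\]
Write $|\Omega|=\Omega'+\|\Omega\|_{L^1(\sigma)}$ in the last integral. The first term contributes at most $2S_{\Theta'}f(x)$. For the second, \eqref{2pi} gives
\[
\frac1{\omega_n|y|^n}=\frac\pi2\int_{S^{n-1}}\frac{c_n|v\cdot y|}{|y|^{n+1}}\,d\sigma(v),
\]
so we can apply \eqref{layer} with $H(\rho)=C\eps^{-1}\min(1,(\eps/\rho)^3)$. Altogether,
\[
T_\Omega^{\#}f\le S_\Theta f+CS_{\Theta'}f+C\|\Omega\|_{L^1(\sigma)}\mathcal Nf.
\]
Theorem \ref{smooth} and Lemma \ref{directional} give the main assertion.

Finally, spherical harmonics of degree $k$ are eigenfunctions of $I-n^{-1}\Delta_S$ with eigenvalue $1+k(k+n-2)/n\le1+k^2$. The assertion for polynomials follows by taking $s=1/\log(e+k)$.
\end{proof}

We now determine the growth for the full vector of order $k$.

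\begin{proof}[Proof of Theorem \ref{vector}]
In this proof, $\lesssim$ allows constants depending only on $k$.

\emph{The lower bound.} Away from the origin, $R^{(k)}$ has a smooth tensor-valued kernel $\mathbf K$. Given $y\ne0$, let $\theta=y/|y|$ and choose a unit vector $\theta'\perp\theta$. The polynomial $P(x)=\operatorname{Re}((\theta+i\theta')\cdot x)^k$ is harmonic, $P(\theta)=1$, and its coefficient tensor has norm at most $2^{k/2}$. Pairing $\mathbf K(y)$ with this tensor and using \eqref{hecke} gives $|\mathbf K(y)|\gtrsim n^{k/2}/(\omega_n|y|^n)$. The unit ball has volume $\omega_n/n$, so $\|\mathbf K\|_{1,\infty}\gtrsim n^{k/2-1}$. Now approximate $\delta_0$ by bump functions and use Fatou's lemma.

\emph{The upper bound.} Let $j:=k-2$ and $A:=n^{j/2}$. It suffices to treat $0\le f\in L^1\cap L^\infty$. Write $f=\mu+\Lambda u$ at level $\lambda$, let $V$ be as in \eqref{V}, and put
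\[
G(\cdot,t):=t^j\nabla^jP_{2t}*u.
\]
Let $\beta\in C_c^\infty(0,\infty)$ satisfy $0\le\beta\le1$ and $|t\beta'|+|t^2\beta''|\le C$. As $\beta$ increases to $1$, Plancherel's theorem shows that
\begin{equation}\label{limit}
\nabla^2\int_0^\infty\beta\,G\,dt\longrightarrow(-1)^k\frac{j!}{2^{j+1}}R^{(k)}\Lambda u\qquad\text{in }L^2.
\end{equation}

We first estimate $G$. Let $q=q(y,t):=nt^2/(t^2+|y|^2)$. The kernel $t^j\nabla^jP_t$ is a sum of a bounded number of terms
\[
O(n^{j-i})\,t^j\,\frac{y^{\otimes(j-2i)}\otimes I^{\otimes i}}{(t^2+|y|^2)^{j-i}}\,P_t(y),\qquad0\le i\le j/2,
\]
up to permutation of indices, with coefficients independent of $y$ and $t$. Each term has norm $\lesssim Aq^{j/2}P_t$, and each of up to two applications of $t\partial_t$ costs a factor $O(1+q)$. Moreover,
\[
P_{2t}/P_t=2(1+3q/n)^{-\frac{n+1}2}\le2e^{-q/2},\qquad4\Delta P_{2t}=-\partial_t^2(P_{2t}).
\]
Setting $D(\cdot,t):=t^{-1}(q^{1/2}e^{-q/4}P_t)*u$, we conclude that
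\begin{equation}\label{Gbound}
|G|+t|\partial_tG|+t^2|\partial_t^2G|+t^2|\Delta_xG|\lesssim AtD\lesssim AtV.
\end{equation}

Next, for $t_0\ge0$ we have $\int_{t_0}^\infty D(x,t)\frac{dt}t\lesssim V(x,t_0)$. Indeed, after dividing the kernels, this reduces to
\[
\int_{t_0}^\infty q^{1/2}e^{-q/4}\Big(\frac{t_0^2+|y|^2}{t^2+|y|^2}\Big)^{\frac{n+1}2}\frac{dt}t\lesssim1.
\]
For $t\le|y|$, this holds because $q$ is comparable to $nt^2/|y|^2$. For $t\ge t_1:=\max(t_0,|y|)$, it holds because the last power is at most $2t_1^2/t^2$. Since $V$ decreases in $t$, the set of $t$ with $V(x,t)<7\lambda$ is a half-line. Lemma \ref{square} therefore gives
\begin{equation}\label{budget}
\iint_{\{V<7\lambda\}}\Big(\frac Dt+\frac t\lambda|\nabla_{x,t}V|^2\Big)\,dx\,dt\lesssim\|f\|_1.
\end{equation}

Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $\varphi:=\vartheta(V/\lambda)$ and $\tilde\varphi:=\vartheta(V/(2\lambda))$. Integration by parts in $x$ and \eqref{Gbound} give
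\[
\int\tilde\varphi^2|\nabla_xG|^2dx\le\int\big(2\tilde\varphi^2|G||\Delta_xG|+4|G|^2|\nabla_x\tilde\varphi|^2\big)dx\lesssim A^2\int_{\{V<7\lambda\}}\big(\lambda D+t^2|\nabla_xV|^2\big)dx.
\]
By \eqref{budget},
\begin{equation}\label{cacc}
\iint_{\{V\le3\lambda\}}|\nabla_xG|^2\,dx\,\frac{dt}t\lesssim A^2\lambda\|f\|_1.
\end{equation}

Now define $W:=\int_0^\infty\beta\varphi G\,dt$, which is smooth and belongs to $W^{2,2}$. Equation \eqref{Veq} gives
\[
\Delta_x\varphi=\lambda^{-2}\vartheta''(V/\lambda)|\nabla_{x,t}V|^2-\partial_t^2\varphi-\tfrac2t\partial_t\varphi.
\]
Integrating the last two terms by parts in $t$, we find
\begin{align*}
\Delta W={}&\int_0^\infty\varphi\Big(\beta\Delta_xG-\partial_t^2(\beta G)+2\partial_t\big(\tfrac{\beta G}t\big)\Big)dt
+\int_0^\infty\frac{\beta\,G}{\lambda^2}\,\vartheta''(V/\lambda)|\nabla_{x,t}V|^2\,dt\\
&+2\int_0^\infty\beta\,\nabla_x\varphi\cdot\nabla_xG\,dt.
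\end{align*}
All the integrands vanish where $V>3\lambda$. The first two integrals have $L^1$ norm $\lesssim A\|f\|_1$ by \eqref{Gbound} and \eqref{budget}. So does the third, by Cauchy--Schwarz, \eqref{budget}, and \eqref{cacc}. From \eqref{hessian} we obtain $\|\nabla^2W\|_{1,\infty}\lesssim A\|f\|_1$, uniformly in $\beta$.

For almost every $x\notin E$ we have $V(x,\cdot)\le\lambda$. Hence $\varphi=1$ near $\{x\}\times\operatorname{supp}\beta$, and $\nabla^2W(x)$ equals the left side of \eqref{limit}. Passing to the limit gives
\[
|\{x\notin E:|R^{(k)}\Lambda u(x)|>A\lambda\}|\lesssim\|f\|_1/\lambda.
\]
Both $|E|$ and $|\{|R^{(k)}\mu|>\lambda\}|$ are at most $\|f\|_1/\lambda$. Therefore $|\{|R^{(k)}f|>2A\lambda\}|\lesssim\|f\|_1/\lambda$, as required.
\end{proof}

It remains to construct the kernel in Theorem \ref{sharp}.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: a density on the line.} Let $p_0$ be the convolution of the probability density proportional to $(1+t^2)^{-2}$ with a fixed even Schwartz probability density whose Fourier transform is supported in $[-1,1]$. Then $p_0$ is comparable to $(1+|t|)^{-4}$, and $|p_0'|\le Cp_0$.

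Let $N:=n^{1/5}$. Choose $\beta\in C_c^\infty((1,N+1))$ with $0\le\beta\le1$, $\beta=1$ on $[2,N]$, and first four derivatives bounded by an absolute constant. Put
\[
b(r):=\frac{\beta(r)}{\sqrt n},\qquad p_1(t):=\frac1\pi\int_0^\infty b(r)\sin(rt)\,dr,\qquad p:=p_0+p_1.
\]
Integration by parts gives $|p_1|+|p_1'|\le Cn^{-1/2}N^2(1+|t|)^{-4}$. So for large $n$, the function $p$ is a smooth positive probability density with $|p'|\le Cp$.

Let $X=(X_1,\dots,X_n)$ have independent coordinates with density $p$. For $r\geq0$,
\[
\E\sin(rX_1)=b(r),\qquad a(r):=\E\cos(rX_1)=\widehat{p_0}(r).
\]
Thus $b=0$ on $[0,1]$ and $a=0$ on $[1,\infty)$. Also $\E X_1=b'(0)=0$ and $\E X_1^2\le C$.

\emph{Step 2: the kernel.} Let $\mathbf p$ be the density of $X$. For a large $D$ to be chosen, define
\[
\Omega_+(\theta):=\omega_n\int_0^D\mathbf p(r\theta)r^{n-1}dr,\qquad\Omega_0(\theta):=\Omega_+(\theta)-\Omega_+(-\theta),\qquad\Omega:=\Omega_0+\tfrac{3\pi}2\omega_nc_n\theta_1.
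\]
These functions are smooth, and $\|\Omega_0\|_{L^1(\sigma)}\le2$. By \eqref{2pi}, $1\le\|\Omega\|_{L^1(\sigma)}\le5$.

The vector $Y:=\nabla\log\mathbf p(X)$ has independent bounded coordinates with mean zero. For a unit vector $v$, differentiating the homogeneous extension of $\Omega_+$ gives
\[
\int_{S^{n-1}}|\partial_v\Omega_+|\,d\sigma\le\E\big[|X||v\cdot Y|\big]+\E\big[|v\cdot X||Y|\big]\le C\sqrt n,
\]
where we used Cauchy--Schwarz. The same bound then holds for $\Omega$. For $0<\tau<1/n$, the map $\theta\mapsto(\theta-\tau v)/|\theta-\tau v|$ is a diffeomorphism of the sphere with Jacobian
\[
\frac{1-\tau v\cdot\theta}{|\theta-\tau v|^n}\ge\frac{1-\tau}{(1+\tau)^n}\ge\frac1{2e}.
\]
Hence $\int|\partial_v\Omega(\theta-\tau v)|\,d\sigma(\theta)\le C\sqrt n$. Integrating over $0<\tau<\delta$ proves the required form of \eqref{jan}.

\emph{Step 3: a periodic test function.} The multiplier of $T_{\Omega_0}$ is
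\[
m_D(\xi)=-i\pi\,\E\big[\operatorname{sgn}(\xi\cdot X)\chi_{\{|X|<D\}}\big].
\]
It is bounded, and continuous away from the origin. As $D\to\infty$, it converges pointwise to $\int_0^\infty\E[e^{-ir\xi\cdot X}-e^{ir\xi\cdot X}]\frac{dr}r$. Let $\widetilde T_D$ be the corresponding multiplier operator on $(\R/2\pi\mathbb Z)^n$, equipped with its probability measure, and let
\[
F(x):=\prod_{i=1}^n(1+\cos x_i)-1.
\]
This trigonometric polynomial has mean zero and $L^1$ norm at most $2$. We have
\[
\E F(x\mp rX)=\prod_{i=1}^n\big(1+a(r)\cos x_i\pm b(r)\sin x_i\big)-1.
\]
Since $b=0$ on $[0,1]$ and $a=0$ on $[1,\infty)$, the functions $\widetilde T_DF$ converge uniformly to
\[
\int_1^{N+1}\Big(\prod_{i=1}^n(1+b(r)\sin x_i)-\prod_{i=1}^n(1-b(r)\sin x_i)\Big)\frac{dr}r.
\]
Consider the set where $\sum_i\sin x_i\ge\sqrt n$. By the central limit theorem, its measure is bounded below by an absolute constant for large $n$. We use $t-t^2\le\log(1+t)\le t$ for $|t|\le\frac12$. On this set the first product is at least $e^{\beta-\beta^2}\ge1$, and the second is at most $e^{-\beta}$. So the integral is at least $(1-e^{-1})\log(N/2)$ there. Taking $D$ large, we obtain $\|\widetilde T_DF\|_{1,\infty}\ge c\log n$.

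\emph{Step 4: transference.} Let $Q_\ell:=[0,2\pi\ell]^n$ for $\ell\in\mathbb N$. Since $m_D$ is bounded and is continuous at the frequencies of $F$, Plancherel's theorem and dominated convergence give
\[
\big\|T_{\Omega_0}(F\chi_{Q_\ell})-\chi_{Q_\ell}\widetilde T_DF\big\|_2^2=o(|Q_\ell|)\qquad\text{as }\ell\to\infty.
\]
As $\|F\chi_{Q_\ell}\|_1\le2|Q_\ell|$, it follows that $\|T_{\Omega_0}\|_{L^1\to L^{1,\infty}}\ge\frac c2\log n$. Finally, $T_\Omega=T_{\Omega_0}+\frac{3\pi}2R_1$, and $R_1$ has weak-type norm at most $16$ by Theorem \ref{main}. The quasi-triangle inequality completes the proof.
\end{proof}

\end{document}
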